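\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[thm]{Remarks}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\def\ber{\mathfrak b}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\Sp{{\mathbb S}}
\def\HH{{\mathbb H}}
\def\CP{{\mathbb{CP}}}
\def\RP{{\mathbb{RP}}}
\def\wt{\widetilde}
\def\ov{\overline}

\begin{document}
\title[The Berstein--\v Svarc theorem in every codimension]
{The Berstein--\v Svarc theorem in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\hgt X$ be the height of the Berstein class of $X$, and let $\rho(d)-1$ be the number of integers in $[1,d]$ congruent to $1,2,3$ or $7$ modulo $8$. We prove:

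\smallskip
\noindent{\bf Theorem.} {\em If $X$ is a connected complex with $\cat X=m$ and $\dim X=m+d$, then $m-d<(\hgt X+1)\rho(d)$.}

\smallskip
\noindent The case $d=0$ is the theorem of Berstein, \v Svarc and Dranishnikov--Rudyak. The estimate is optimal up to an additive constant in the height: for all $m$ and $d$, the least possible height differs from $m/\rho(d)$ by at most $3$.

We also show that Rudyak's conjecture, that a map of degree one cannot raise the category, fails in every dimension $n\ge5$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Lusternik--Schnirelmann category $\cat X$ is normalized so that contractible spaces have category $0$, as in \cite{CLOT}. Let $X$ be a connected $CW$-complex with fundamental group $\pi$, and let $I\subset\Z[\pi]$ be the augmentation ideal. The {\em Berstein class} $\ber=\ber_X\in H^1(X;I)$ is the image of $1\in H^0(X;\Z)$ under the connecting homomorphism of $0\to I\to\Z[\pi]\to\Z\to0$. Its {\em height} $\hgt X$ is the largest $k\ge0$ with $\ber^k\ne0$ in $H^k(X;I^{\otimes k})$. One always has $\hgt X\le\cat X\le\dim X$.

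The following is due to Berstein \cite{Be} and \v Svarc \cite{Sv} for $n\ge3$, and to Dranishnikov and Rudyak \cite{DR} for $n=2$.

\begin{thm}\label{t:old}
If $\dim X=\cat X=n$, then $\hgt X=n$.
\end{thm}

When the category is smaller than the dimension, the closest result known to us is Dranishnikov's inequality \cite{Dr}
\begin{equation}\label{e:dr}
2\cat X\le\dim X+\cd\pi .
\end{equation}
It is derived from a stronger one, with the category of the classifying map $X\to B\pi$ in place of $\cd\pi$. One might hope to put $\hgt X$ there instead. This turns out to be false, and the correct statement involves the function
\[
\rho(d)=1+\#\{\,i:\ 1\le i\le d,\ \ i\equiv1,2,3,7 \pmod 8\,\}.
\]
Its values for $d=0,1,2,\dots$ are $1,2,3,4,4,4,4,5,5,6,\dots$, and
\begin{equation}\label{e:rho}
2\rho(d)-5\le d\le2\rho(d)-2 .
\end{equation}

\begin{thm}\label{t:main}
If $X$ is a connected complex with $\cat X\ge m$ and $\dim X\le m+d$, then
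\[
m-d<(\hgt X+1)\,\rho(d).
\]
\end{thm}

For $d=0$ this is Theorem~\ref{t:old}. The factor $\rho(d)$ cannot be lowered for any $d$:

\begin{thm}\label{t:ex}
Let $d\ge0$, $r\ge2$ and $2\le m\le2r\rho(d)-2$. There is a finite connected complex $X$ with $\pi_1(X)=\Z/2$, $\dim X\le m+d$, $\cat X\ge m$ and $\hgt X\le2r$.
\end{thm}

For instance, there is a $7$-complex of category $6$ and height at most $4$. Together the two theorems determine, up to an absolute constant, what the dimension and the category say about the height.

\begin{thm}\label{t:sharp}
For $1\le m\le n$, let $h(n,m)$ be the least height of a connected complex of dimension $\le n$ and category $\ge m$. Then
\[
\Bigl|\,h(n,m)-\frac m{\rho(n-m)}\Bigr|\le3 .
\]
\end{thm}

We do not determine $h(n,m)$ exactly.

In \cite{DR} the Berstein class is also applied to maps of degree one. Rudyak's conjecture \cite{Ru1,Ru2} asserts that $\cat M\ge\cat N$ for every map $M\to N$ of degree one between closed oriented manifolds. It holds in dimensions $\le4$ \cite{Ru2}, for normal maps in a stable range \cite{DS}, and for simply connected spin manifolds of dimension $\le8$ \cite{DK}. We prove a weaker inequality in general, and disprove the conjecture in every dimension $\ge 5$.

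\begin{thm}\label{t:deg}
{\rm(i)} If $M\to N$ is a map of degree one between closed connected oriented $n$-manifolds, then
\[
\cat M>\frac{\cat N}{\rho(n-\cat N)}-3 .
\]

{\rm(ii)} For each $n\ge5$ there is a map $M\to N$ of degree one between closed connected oriented smooth $n$-manifolds with $\cat M<\cat N=n-1$. One can have $\cat M\le3$ for $n=5$, and $\cat M\le\lceil n/2\rceil+1$ for $n\ge6$.
\end{thm}

The proof of Theorem~\ref{t:main} combines a stable version of the argument of \cite{Dr} with the Adams vanishing line. The examples of Theorem~\ref{t:ex} are detected by connective $K$-theory. The idea of matching a vanishing line against a $K$-theoretic lower bound goes back to Stolz's computation of the level of real projective spaces \cite{St}, which corresponds to the case $r=1$ of Section~\ref{s:K}. The targets $N$ in Theorem~\ref{t:deg}(ii) owe their category to the Hopf map $\eta$, as in Bolotov's examples \cite{Bo}. That a non-spin $2$-sphere can remove an obstruction of this kind was used by Bolotov and Dranishnikov \cite{BD} in the study of macroscopic dimension.

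\section{The Berstein class and stable Euler classes}

We use local systems of spectra over $X$, that is, parametrized spectra. Smash products, their powers and Postnikov truncations are taken fiberwise. An ordinary spectrum, such as the sphere spectrum $\Sp$, is regarded as a constant system. Thus $[\Sp,E]$ is the group of homotopy classes of sections of $E$.

Call $E$ {\em $q$-connective} if its fibers have no homotopy below degree $q$. In that case $[\Sp,E]=0$ over any complex of dimension $<q$. Hence $[\Sp,E]\to[\Sp,\tau_{\le n}E]$ is injective for every $E$ when $\dim X\le n$.

For a fibration $Y\to X$, let $Y_+$ be the fiberwise suspension spectrum of $Y$ with a disjoint base point added. The path fibration and the universal covering give cofiber sequences
\[
PX_+\to\Sp\xrightarrow{\,e\,}C,\qquad \wt X_+\to\Sp\xrightarrow{\,e_\pi\,}C_\pi .
\]
Both $C$ and $C_\pi$ are $1$-connective, with $\pi_1=I$. There is a natural map $C\to C_\pi$ taking $e$ to $e_\pi$. Its fiber $C'$ is the cofiber of $PX_+\to\wt X_+$, and is $2$-connective because $\Omega X\to\pi$ is $1$-connected.

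\begin{prop}\label{p:euler}
If $\cat X<m$, then $e^m=0$ in $[\Sp,C^m]$. The converse holds if $\dim X\le2m-3$.
\end{prop}

\begin{proof}
We have $\cat X<m$ if and only if the Ganea fibration $G_{m-1}(X)\to X$ has a section \cite{Sv,CLOT}. This fibration is the $m$-fold fiberwise join of $PX\to X$, so its fiber is $(m-2)$-connected and its stable cohomotopy Euler class is $e^m$. A section makes this class vanish. Conversely, a fibration with $s$-connected fiber and zero stable Euler class over a complex of dimension $\le2s+1$ has a section \cite[\S3]{KW}.
\end{proof}

Let $\ov H=\tau_{\ge1}\Sp$ be the fiber of the unit $\Sp\to H\Z$.

\begin{prop}\label{p:hur}
The image of $e_\pi^k$ in $[\Sp,H\Z\wedge C_\pi^k]=H^k(X;I^{\otimes k})$ is $\pm\ber^k$. So if $\ber^k=0$, then $e_\pi^k$ lifts to $\ov H\wedge C_\pi^k$.
\end{prop}

\begin{proof}
Smashing the sequence that defines $e_\pi$ with $H\Z$ gives $H\Z[\pi]\to H\Z\to\Sigma HI$. This settles $k=1$. Since $I$ is free abelian, the general case follows by taking powers.
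\end{proof}

The next statement is the stable counterpart of the main result of \cite{Dr}.

\begin{prop}\label{p:factor}
For $0\le d<m$, the composite $\Sp\xrightarrow{e^m}C^m\to\tau_{\le m+d}C^m$ factors through $e_\pi^{m-d}\colon\Sp\to C_\pi^{m-d}$.
\end{prop}

\begin{proof}
Given a map $A\to B$, filter $B^m$ as follows. For $J\subset\{1,\dots,m\}$, form the smash product with $B$ in the positions in $J$ and $A$ elsewhere. Let $\Phi_i(A\to B)$ be the homotopy colimit of these over $|J|\le i$. Then $\Phi_m=B^m$, and $\Phi_i/\Phi_{i-1}$ is a wedge of copies of $(B/A)^i\wedge A^{m-i}$.

The map $e$ is part of a map of arrows from $\wt X_+\to\Sp$ to $C'\to C$, and both arrows have cofiber $C_\pi$. Put $i=m-d-1$. The system $C_\pi^j\wedge (C')^{m-j}$ is $(2m-j)$-connective, so $\Phi_i(C'\to C)$ is $(m+d+1)$-connective. Therefore our composite factors through
\[
\Sp\to D=\Sp/\Phi_i(\wt X_+\to\Sp).
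\]

The system $D$ is $(m-d)$-connective, and the map $\Sp\to D$ is pulled back from $B\pi$. Over $B\pi$, the fiber of $e_\pi^{m-d}$ is $Y_+$, where the fiber of $Y\to B\pi$ is the $(m-d)$-fold join of $\pi$. This join is a free $\pi$-complex of dimension $m-d-1$. Maps $Y_+\to D$ are sections of $D$ over its quotient by $\pi$, so they are null. Hence $\Sp\to D$ factors through $e_\pi^{m-d}$.
\end{proof}

\section{Powers that vanish}

Let $a(1)<a(2)<\cdots$ be the positive integers congruent to $1,2,3,7$ modulo $8$. Thus $d<a(\rho(d))$. For every prime $p$, the cohomology of the mod $p$ Steenrod algebra satisfies
\begin{equation}\label{e:van}
\Ext^{s,s+i}(\F_p,\F_p)=0\quad\text{for } s\ge1,\ 0<i<a(s).
\end{equation}
For $p=2$ this is Adams' vanishing theorem \cite{Ad}. For odd $p$ the groups vanish in the larger range $0<i<(2p-2)s-2$ \cite{Li}. We need the following consequence; compare \cite{Ma}.

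\begin{lem}\label{l:adams}
For $\rho=\rho(d)$, the map of spectra $\ov H^{\rho}\to\Sp\to\tau_{\le d}\Sp$ is null.
\end{lem}

\begin{proof}
Let $Z$ be the $d$-skeleton of a cell structure of finite type on $\ov H^\rho$. Since $\ov H^\rho/Z$ is $(d+1)$-connective, it is enough to show that $Z\to\ov H^\rho\to\ov H$ is null. This map is an element of the finite group $\pi_0(DZ\wedge\ov H)$, where $DZ$ is the dual of $Z$. The map $\ov H\to\Sp$ is zero in mod $p$ homology, so our element has mod $p$ Adams filtration $\ge\rho-1$ for every $p$. It therefore suffices to prove that
\[
\Ext^{s,s}(H^*(DZ\wedge\ov H),\F_p)=0\quad\text{for }s\ge\rho-1 .
\]
Filtering $H^*(DZ)$ by degree reduces this to the vanishing of the groups $\Ext^{s,s+i}(H^*\ov H,\F_p)$ for $i\le d$. For $i\le0$ they vanish by connectivity. The $\Ext$ groups of $H^*(H\Z)$ lie in stem $0$, so for $i>0$ our group is isomorphic to $\Ext^{s+1,s+1+i}(\F_p,\F_p)$. This is zero by \eqref{e:van}, because $i\le d<a(\rho)\le a(s+1)$.
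\end{proof}

\begin{prop}\label{p:vanish}
If $\ber^{k+1}=0$, $\dim X\le m+d$ and $m-d\ge(k+1)\rho(d)$, then $e^m=0$.
\end{prop}

\begin{proof}
Put $\rho=\rho(d)$ and $T=\tau_{\le m+d}C^m$. By Proposition~\ref{p:hur}, $e_\pi^{m-d}$ lifts to $\ov H^\rho\wedge C_\pi^{m-d}$. By Proposition~\ref{p:factor}, the image of $e^m$ in $[\Sp,T]$ then lifts to $\ov H^\rho\wedge T$.

The homotopy of $T$ lies in degrees $m,\dots,m+d$. So the map $T\to(\tau_{\le d}\Sp)\wedge T$ has a left inverse, given by applying $\tau_{\le m+d}$. By Lemma~\ref{l:adams}, $\ov H^\rho\wedge T\to T$ is null. Thus $e^m$ maps to zero in $[\Sp,T]$, and hence is zero.
\end{proof}

\section{Powers that survive}\label{s:K}

In this section $ku$ is connective complex $K$-theory localized at $2$, and $H=H\Z_{(2)}$. We have $ku^*=\Z_{(2)}[v]$, with $v$ of cohomological degree $-2$, and the formal group law is $x+y+vxy$.

Fix $\rho\ge1$. Let $J$ be the fiber of $ku\to H\F_2$, and let $P$ be the $ku$-module cofiber of
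\[
\Sigma^{2\rho-2}J\to\Sigma^{2\rho-2}ku\xrightarrow{\,v^{\rho-1}\,}ku .
\]
Then $\pi_*P=\Z_{(2)}[v]/(v^\rho,2v^{\rho-1})$. The module $P$ is built from finitely many copies of $\Sigma^iH=\Sigma^i ku/v$ with $0\le i\le2\rho-1$.

\begin{lem}\label{l:unit}
If $\rho=\rho(d)$, the composite $\tau_{>d}\Sp\to\Sp\to ku\to P$ is null.
\end{lem}

\begin{proof}
It suffices to factor $\tau_{>d}\Sp\to ku$ through a $(2\rho-2)$-connective spectrum whose $\pi_{2\rho-2}$ maps into $2\pi_{2\rho-2}ku$, since such a spectrum lifts to $\Sigma^{2\rho-2}J$. We may take $d$ minimal for the given $\rho$. The case $d=0$ is clear.

If $d=8q-1$ or $d=8q+1$, then $d+1=2\rho-2$. The spectrum $\tau_{>d}\Sp$ itself works, as $\pi_{d+1}\Sp$ is finite.

If $d=8q+2$, then $2\rho-2=8q+4$. We use $\tau_{>d}ko=\tau_{\ge8q+4}ko$, since complexification is multiplication by $2$ on $\pi_{8q+4}$.

If $d=8q+3$, then $2\rho-2=8q+6$. The map $\tau_{>d}\Sp\to\tau_{\ge8q+4}ko$ is zero on $\pi_{8q+4}$, so it lifts to $\tau_{\ge8q+5}ko=\tau_{\ge8q+8}ko$.
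\end{proof}

Put $W_q=\Omega^\infty\Sigma^qMU$ for $q>0$. We use Wilson's theorem: $H^*(W_q;\Z_{(2)})$ is a polynomial algebra on even-dimensional generators for $q$ even, and an exterior algebra on odd-dimensional generators for $q$ odd. This is \cite[Theorem 3.3]{Wi}, combined with the splitting of $MU_{(2)}$ into even suspensions of $BP$.

Fix $r\ge2$. Choose homogeneous reduced classes $x_1,x_2,\ldots\in ku^*(W_{2r})$, of nondecreasing degree, that lift polynomial generators of $H^*(W_{2r};\Z_{(2)})$.

\begin{lem}\label{l:susp}
The double cohomology suspensions $\sigma^2x_i\in H^*(W_{2r-2};\F_2)$ of the mod $2$ reductions of the $x_i$ are linearly independent.
\end{lem}

\begin{proof}
The Eilenberg--Moore spectral sequences of the path fibrations over $W_{2r}$ and $W_{2r-1}$ collapse. The first does so because its $E_2$-term is generated by $\Tor_1$, and the second because its $E_2$-term lies in even total degrees. So in both cases $\sigma$ is injective on indecomposables. The classes $\sigma x_i$ are primitive of odd degree. A decomposable primitive is a square, so they remain independent modulo decomposables.
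\end{proof}

Choose $\nu\ge1$ so that $\deg x_{\nu+1}>2(r+1)\rho$, and set
\[
B=\CP^\infty\times(W_{2r-2})^\nu,\qquad E=\CP^\infty\times(\CP^\infty)^\nu\times B,\qquad Z=\CP^\infty\times W_{2r}.
\]
Let $L,L_1,\dots,L_\nu$ be the Hopf bundles of the first $\nu+1$ factors of $E$, and let $c,z_1,\dots,z_\nu\in ku^2(E)$ be their Euler classes. Let $t_l\in MU^{2r-2}(B)$ be the projection onto the $l$th copy of $W_{2r-2}$. Define $\varphi_0,\varphi\colon E\to W_{2r}$ to be the $MU$-cohomology classes
\[
\varphi_0=c_1(L)^r-\sum_lc_1(L_l)\,t_l,\qquad
\varphi=c_1(L)^r-\sum_lc_1(L_l^{\otimes2})\,t_l .
\]
Let $Y$ be the homotopy fiber of $(L^{\otimes2},\varphi)\colon E\to Z$, given a $CW$ structure with finite skeleta.

The homotopy sequence shows that $Y$ is connected and $\pi_1(Y)=\Z/2$. Also $L|_Y=\xi\otimes\mathbb C$, where $\xi$ is the nontrivial real line bundle. Put $w=w_1(\xi)$. The mod $2$ reduction of $\varphi$ is $c_1(L)^r$, so $w^{2r}=0$ on $Y$. The class $\ber^{2r+1}$ comes from $H^{2r+1}(\RP^\infty;I)=\Z/2$, where it is the Bockstein of $w^{2r}$. Therefore
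\begin{equation}\label{e:height}
\hgt Y\le2r .
\end{equation}

\begin{prop}\label{p:survive}
For $j<r\rho$, the image of $c^j$ in $P^{2j}(Y)$ is nonzero.
\end{prop}

\begin{proof}
All degrees below are cohomological. Put $A=ku^*(E)$. It is concentrated in even degrees, and it is a domain, being $v$-torsion free and $v$-adically separated with $A/v$ polynomial. Let
\[
f_0=2c+vc^2,\qquad f_i=\varphi^*x_i\quad(1\le i\le\nu).
\]
We first find a quotient of a localization of $A$ in which the $f_i$ vanish and $c^j$ does not. We then compare it with the cohomology of $Y$.

\smallskip
{\em Step 1: solving the equations $f_i=0$.}
We have $A/v^\rho=\Lambda[c,z_1,\dots,z_\nu]$, where $\Lambda=ku^*(B)/v^\rho$. Let $F_i(c,z)$ be the image of $\varphi_0^*x_i$ in this ring. Then, modulo $v^\rho$,
\[
f_i=F_i(c,\,2z_1+vz_1^2,\dots,2z_\nu+vz_\nu^2).
\]
Since $W_{2r}$ is $(2r-1)$-connected, $F_i(c,0)$ is divisible by $c^r$.

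Let $\Delta=\det(\partial F_i/\partial z_l)(0,0)\in\Lambda$. Restrict $\varphi_0$ to $\CP^1\times B$, where $\CP^1$ lies in the $l$th factor of $(\CP^\infty)^\nu$. This shows that the $(i,l)$ entry reduces to $t_l^*\sigma^2x_i$ in $\Lambda/(2,v)=H^*(B;\F_2)$. So $\Delta$ reduces to the sum, over all permutations $\tau$, of the classes $\sigma^2x_{\tau(1)}\times\dots\times\sigma^2x_{\tau(\nu)}$. By Lemma~\ref{l:susp} this is nonzero.

Let $y\in\Lambda$ be the $(r+1)$st power of the Euler class of the first factor of $B$, and put
\[
\Lambda'=\Lambda[\Delta^{-1}][c]/(2+vc,\ c^r-vy).
\]
Here $c$ is nilpotent, and the Jacobian is invertible modulo $c$. Newton's iteration, started at $z=0$, therefore gives homogeneous elements $u_l\in\Lambda'$ with $F_i(c,c^ru_1,\dots,c^ru_\nu)=0$ for $1\le i\le\nu$. Put
\[
Q=\Lambda'[z_1,\dots,z_\nu]/(z_l^2-cz_l-yu_l:\ 1\le l\le\nu).
\]
In $Q$ we have
\[
2z_l+vz_l^2=v(z_l^2-cz_l)=vyu_l=c^ru_l .
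\]
So $f_0,\dots,f_\nu$ all vanish in $Q$.

Choose homogeneous lifts of $\Delta$ and $y$ to $A$, and of the $u_l$ to $A[\Delta^{-1}]$. Then $Q$ is the quotient of $A[\Delta^{-1}]$ by the sequence
\begin{equation}\label{e:seq}
v^\rho,\quad 2+vc,\quad c^r-vy,\quad z_l^2-cz_l-yu_l\ \ (1\le l\le\nu).
\end{equation}
Modulo $v$, the terms after the first become $2$, $c^r$, and monic polynomials in the separate variables $z_l$. These form a regular sequence. The quotient $Q/v$ is free over $H^*(B;\F_2)[\Delta^{-1}]$ on the monomials $c^iz_1^{\epsilon_1}\cdots z_\nu^{\epsilon_\nu}$ with $i<r$ and $\epsilon_l\le1$.

The $v$-adic filtration of $A[\Delta^{-1}]/v^\rho$ has $\rho$ quotients, each isomorphic to $A[\Delta^{-1}]/v$. It follows that \eqref{e:seq} is regular and that $v^{\rho-1}\colon Q/v\to Q$ is injective. Hence
\begin{equation}\label{e:nonzero}
c^{r\rho-1}=v^{\rho-1}y^{\rho-1}c^{r-1}\ne0\quad\text{in }Q .
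\end{equation}

\smallskip
{\em Step 2: realizing $Q$.}
We work with modules over commutative ring spectra \cite{EKMV}. Let $R=ku^E$ be the function spectrum, with homotopy ring $A$, and let $R'=R[\Delta^{-1}]$. Let $\mathcal Q$ be the smash product over $R'$ of the modules $R'/b$, as $b$ runs through \eqref{e:seq}. By regularity, $\pi_*\mathcal Q=Q$.

Each $b$ is a nonzerodivisor, so $R'/b$ has no odd homotopy. Consequently a module self-map of $R'/b$ of even degree is determined by its value on $1$, and multiplication by $b$ is null on $R'/b$. So every homogeneous element of the ideal generated by \eqref{e:seq} acts on $\mathcal Q$ by a null module map. In particular each $\mathcal Q\to\mathcal Q/f_i$ has a retraction. By induction, the unit $R\to\mathcal Q$ extends to a map
\[
K=R/f_0\wedge_R\dots\wedge_RR/f_\nu\longrightarrow\mathcal Q .
\]

\smallskip
{\em Step 3: comparing $K$ with $Y$.}
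Let $D=ku^Z$, and let $x_0$ be the Euler class of the first factor of $Z$. It pulls back to $f_0$. Put $K_D=D/x_0\wedge_D\dots\wedge_DD/x_\nu$. The $x_i$ vanish at the base point, so $D\to ku$ extends over $K_D$. We obtain a map under $R$
\[
\kappa\colon K=R\wedge_DK_D\to R\wedge_Dku\to ku^Y .
\]
Its reduction modulo $v$ is the composite
\[
H^E\wedge_{H^Z}(K_D/v)\to H^E\wedge_{H^Z}H\to H^Y .
\]

The second arrow is an equivalence by the Eilenberg--Moore theorem, as $Z$ is simply connected and all the spaces are of finite type. The fiber of $K_D/v\to H$ has as its homotopy the augmentation ideal of $\Z_{(2)}[x_{\nu+1},x_{\nu+2},\dots]$. By the K\"unneth spectral sequence, computed with the bar resolution, the fiber of $\kappa/v$ has homotopy only in degrees $\ge\deg x_{\nu+1}$.

Hence the fiber of $\kappa\wedge_{ku}P$ has homotopy only in degrees at least $\deg x_{\nu+1}-2\rho+1>2r\rho$. Since $P$ is a finite $ku$-module, $ku^Y\wedge_{ku}P=P^Y$. Thus $\pi_*(K\wedge_{ku}P)\to P^*(Y)$ is injective in degree $2j$.

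\smallskip
{\em Step 4.}
Suppose that $c^j$ vanishes in $P^*(Y)$. By Steps 3 and 2, it vanishes in $\pi_*(\mathcal Q\wedge_{ku}P)$. By the definition of $P$, we then have $c^j=v^{\rho-1}u$ for some $u\in Q$ that maps to zero in
\[
\pi_*(\mathcal Q\wedge_{ku}H\F_2)=\pi_*((\mathcal Q/v)/2).
\]
The even homotopy of $\mathcal Q/v$ is $Q/v$, which is annihilated by $2$. So $u\in vQ$, and $c^j=0$ in $Q$. This contradicts \eqref{e:nonzero}.
\end{proof}

\section{Applications to the category of complexes}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Put $k=\hgt X$ and suppose that $m-d\ge(k+1)\rho(d)$.

If $k\ge2$, then $m-d\ge3$, so $\dim X\le2m-3$. Propositions~\ref{p:vanish} and~\ref{p:euler} give $\cat X<m$, a contradiction.

If $k\le1$, the map $H^{k+1}(\pi;I^{\otimes(k+1)})\to H^{k+1}(X;I^{\otimes(k+1)})$ is injective, so $\ber^{k+1}$ vanishes on $B\pi$. Every class in $H^{k+1}(\pi;-)$ is an image of $\ber^{k+1}$ under a coefficient homomorphism \cite[Corollary 3.5]{DR}. Hence $\cd\pi\le k$. Now \eqref{e:dr} gives $m-d\le k$, again a contradiction.
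\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ex}]
Take the space $Y$ of Section~\ref{s:K} with $\rho=\rho(d)$, and put $j=\lceil m/2\rceil$. Then $j<r\rho$. We claim that the skeleton $Y^{(2j+d)}$ has category at least $2j$.

Otherwise the bundle $V=jL=2j\xi$ has a nowhere zero section over this skeleton, and its stable Euler class $\Sp\to S^V$ vanishes there. The image of this class in $\tau_{\le2j+d}S^V=S^V\wedge\tau_{\le d}\Sp$ then vanishes on all of $Y$. So the class lifts to $S^V\wedge\tau_{>d}\Sp$, and by Lemma~\ref{l:unit} it maps to zero in $[\Sp,S^V\wedge P]$. The $ku$-Thom isomorphism identifies this image with $c^j\in P^{2j}(Y)$. This contradicts Proposition~\ref{p:survive} and proves the claim.

Removing the top cells lowers the category by at most one. So $X=Y^{(m+d)}$ has $\cat X\ge m$ for odd $m$ as well. Its fundamental group is $\Z/2$, and $\hgt X\le2r$ by \eqref{e:height}.
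\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
Put $d=n-m$ and $\rho=\rho(d)$. Theorem~\ref{t:main} and \eqref{e:rho} give
\begin{equation}\label{e:lower}
h(n,m)>\frac{m-d}\rho-1>\frac m\rho-3 .
\end{equation}

If $m\le d+3$, put $i=\min(m,3)$. The product $(S^1)^i\times(S^2)^{m-i}$ has category $m$, dimension $\le n$ and height $\le3$.

If $m>d+3$, let $r$ be the least integer with $m\le2r\rho-2$. Then $r\ge2$ by \eqref{e:rho}, and $2(r-1)\rho\le m+1$. Theorem~\ref{t:ex} gives $h(n,m)\le2r\le m/\rho+3$.
\end{proof}

\section{Applications to maps of degree one}

\begin{proof}[Proof of Theorem~\ref{t:deg}{\rm(i)}]
A map $f\colon M\to N$ of degree one is injective in cohomology with local coefficients, by Poincar\'e duality. So $(f^*\ber_N)^k\ne0$ for $k=\hgt N$, and $\cat M\ge\hgt N$. Now apply \eqref{e:lower}.
\end{proof}

Part (ii) consists of the next two propositions.

\begin{prop}\label{p:six}
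For $n\ge6$ there is a map $M\to N$ of degree one between closed oriented $n$-manifolds with $\cat N=n-1$ and $\cat M\le\lceil n/2\rceil+1$.
\end{prop}

\begin{proof}
Put $s=\lfloor n/2\rfloor\ge3$. We use surgery below the middle dimension \cite[Theorem 1.2]{Wa}: a normal map from a compact manifold of dimension $\ge2s$ to a finite complex with a stable bundle is normally bordant, relative to the boundary, to an $s$-connected one.

Let $T=(S^1)^{n-1}$, and frame $T\times S^1$ using the nonbounding framing of the last factor. Framed surgery on the projection to $T$ gives an $s$-connected map $N\to T$. The composite $N\to T\to S^{n-1}$ takes the framed fundamental class of $N$ to $\eta\ne0$. This composite is a product of $n-1$ reduced stable cohomotopy classes, so $\cat N\ge n-1$. Since $\ber_N$ comes from $T$, Theorem~\ref{t:old} gives $\cat N=n-1$.

Equip $N\times S^2$ and $T\times S^2$ with the pullback of the Hopf bundle of $S^2$. The inclusion $N\to N\times S^2$ is a normal map, and surgery turns it into an $s$-connected map $M\to N\times S^2$. The projection $M\to N$ has degree one.

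The composite $\psi\colon M\to T\times S^2$ is $s$-connected and is normally bordant to $T\times S^1\to T\times\{*\}$. It is normally null-bordant, because the Thom spectrum of the Hopf bundle is a suspension of the cofiber of $\eta$. Choose a null-bordism $W$ such that $W\to T\times S^2$ is $s$-connected. Then $(W,M)$ is $(s-1)$-connected. By duality, the cohomology of $W$ with any local coefficients vanishes above degree $m=n+1-s$.

The fiber of $G_m(T\times S^2)\to T\times S^2$ is $(m-1)$-connected. So $W\to T\times S^2$ lifts to $G_m(T\times S^2)$, and hence so does $\psi$. On fibers, the map $G_m(M)\to\psi^*G_m(T\times S^2)$ is the $(m+1)$-fold join of the $(s-1)$-connected map $\Omega\psi$. It is therefore $n$-connected, since $m+s-1=n$. Thus $G_m(M)\to M$ has a section, and $\cat M\le m=\lceil n/2\rceil+1$.
\end{proof}

In dimension $5$ we give explicit manifolds. We use Poincar\'e duality for a local system of spectra $F$ over a closed manifold $M$ \cite[\S4]{KW}:
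\begin{equation}\label{e:dual}
[\Sp,F]\cong\pi_0\operatorname*{hocolim}_M\,(F\wedge S^{-TM}).
\end{equation}

\begin{prop}\label{p:five}
There is a closed oriented $5$-manifold $N$ with $\cat N=4$ such that a blow-up $M$ of $N$ along a circle has $\cat M\le3$. The blow-down map $M\to N$ has degree one.
\end{prop}

\begin{proof}
{\em The manifold $N$.}
Let $G=\mathrm{Pin}(2)=S^1\cup\mathbf jS^1$ act on the quaternions $\HH$ by left multiplication. We use the quadratic map familiar from Seiberg--Witten theory,
\[
\mu=(\mu_1,\mu_2,\mu_3)\colon\HH\to\operatorname{Im}\HH,\qquad\mu(q)=\bar q\,\mathbf i\,q .
\]
It is $S^1$-invariant, changes sign under $\mathbf j$, and restricts to the Hopf map on $S^3$. Put
\[
N=\{(q_1,q_2)\in S^7:\ \mu_1(q_1)+\mu_1(q_2)=0\}/G .
\]
Since $\mu_1(z+z'\mathbf j)=|z|^2-|z'|^2$, this is a free quotient of $S^3\times S^3$, and $\pi_1(N)=\Z/2$.

Let $\xi$ and $V$ be the bundles over $N$ associated with the sign representation of $G$ and with $\HH$, and put $w=w_1(\xi)$. Then
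\[
TN\oplus2\xi\oplus\mathbb R\cong2V ,
\]
where one copy of $\xi$ is the Lie algebra of $G$ and the other is normal to the hypersurface. As $V$ is an $SU(2)$-bundle, $N$ is orientable and $w_2(N)=w^2$.

Here $C_\pi=S^\xi$. The map $\mu$ gives a map $S^V\to S^{3\xi}$ that is $\eta$ on each fiber, and $e_\pi^3$ is the image of the stable Euler class of $V$. Since $S^V$ is $4$-connective, Proposition~\ref{p:hur} gives $\ber^3=0$. In particular $\cat N\le4$, by Theorem~\ref{t:old}.

Likewise, $e_\pi^4$ is the image under $\mu\wedge1$ of the stable Euler class of $V\oplus\xi$. The section $(q_1,\mu_2(q_2))$ of $V\oplus\xi$ has exactly one zero, and that zero is nondegenerate. So under \eqref{e:dual}, $e_\pi^4$ is $\eta$ on the bottom cell of the Thom spectrum $N^{4\xi-TN}$.

In the Atiyah--Hirzebruch spectral sequence, this element can be hit only by $d_2\colon H_2(N;\Z)\to\Z/2$, which is evaluation of $w_2(4\xi-TN)=w^2$. That map is zero because $H_2(\RP^\infty;\Z)=0$. Thus $e_\pi^4\ne0$, so $e^4\ne0$ and $\cat N=4$.

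\smallskip
{\em The manifold $M$.}
Take an embedded circle representing the generator $g$ of $\pi_1(N)$. Complex conjugation preserves the orientation of $\mathbb C^2$. So a tubular neighborhood of the circle can be identified with the mapping torus of conjugation on the unit ball of $\mathbb C^2$. Let $M$ be obtained by blowing up the origin in each of these balls.

The blow-down map $M\to N$ has degree one and is an isomorphism on $\pi_1$, so $\ber_M^3=0$. The exceptional line in one ball gives a class $t\in\pi_2(M)$ with
\[
\langle w_2(M),t\rangle=1,\qquad g\cdot t=-t .
\]
By Proposition~\ref{p:euler}, it remains to show that $e^4=0$ over $M$.

Let $C_0$ be the fiber of $C$ at the base point, and let $x$ generate $\pi_1C_0=I\cong\Z$, so that $gx=-x$. By \eqref{e:dual}, inclusion of the fiber defines a homomorphism
\[
\iota\colon\pi_5(C_0^4)\to[\Sp,C^4].
\]
It is $g$-invariant because $M$ is orientable.

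By Propositions~\ref{p:hur} and~\ref{p:factor}, with $m=4$ and $d=1$, the image of $e^4$ in $\tau_{\le5}C^4$ lifts to $\ov H\wedge\tau_{\le5}C^4$. This system and $\ov H\wedge C^4$ are both $5$-connective, with $\pi_5=\Z/2$ generated by $\eta x^4$. So both have $H^5(M;\Z/2)=\Z/2$ as their group of sections. It follows that $e^4$ is a multiple of $\iota(\eta x^4)$. We show that this element is zero.

A local system over $S^2$ with fiber $F_0$ has a clutching map $\theta\colon\Sigma F_0\to F_0$, and its homotopy colimit is the cofiber of $\theta$. On smash products $\theta$ acts as a derivation. Pull $C^4\wedge S^{-TM}$ back along $t$. On $S^{-TM}$ we have $\theta=\eta$, since $\langle w_2,t\rangle=1$. Therefore
\begin{equation}\label{e:wang}
\iota(\eta x^4)+\sum_{i=0}^3\pm\,\iota\bigl(x^i\,\theta(x)\,x^{3-i}\bigr)=0 .
\end{equation}

We have $H_2(C_0)=H_1(\Omega M)$, and $x$ corresponds to $[g]-[1]\in H_0(\Omega M)$. In homology, $\theta$ is left multiplication by the class $\hat t\in H_1(\Omega M)$ adjoint to $t$. The relation $g\cdot t=-t$ gives
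\[
\hat t\,([g]-[1])=-([g]+[1])\,\hat t .
\]
The Hurewicz map $\pi_2C_0\to H_2C_0$ is onto, with kernel generated by $\eta x$. Hence $\theta(x)=u+gu+\epsilon\eta x$ for some $u\in\pi_2C_0$ and $\epsilon\in\{0,1\}$.

Put $z=x^iux^{3-i}$. Since $g$ acts by $-1$ on each of the three factors $x$, we have $x^i(u+gu)x^{3-i}=z-gz$, and $\iota$ annihilates this element. So each of the four terms of the sum in \eqref{e:wang} equals $\epsilon\,\iota(\eta x^4)$, which has order at most $2$. The sum is therefore zero, and $\iota(\eta x^4)=0$.
\end{proof}

\begin{remarks}
1. If $\cat N=n-1$, Theorem~\ref{t:main} gives $\cat M\ge\hgt N>n/2-2$ for every map $M\to N$ of degree one. So the loss of category in Proposition~\ref{p:six} is within $3$ of the largest possible for such targets.

2. In both examples $w_2(M)$ is not pulled back from $N$. The maps are therefore not normal, in agreement with \cite{DS}.
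\end{remarks}

\end{document}
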